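\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\numberwithin{equation}{section}

\title[Closed self-shrinking solutions of higher genus]{On closed self-shrinking solutions of higher genus to Lagrangian Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed orientable surface of sufficiently large genus can be immersed in $\C^2$ as a Lagrangian self-shrinker. The same holds for every closed non-orientable surface whose Euler characteristic is even and sufficiently negative. Thus, with finitely many exceptions, a closed surface occurs as a Lagrangian self-shrinker in $\C^2$ if and only if its Euler characteristic is even. To our knowledge, all the closed examples known before are tori or Klein bottles. The new ones come from doubly periodic solutions, with isolated singularities, of the scalar equation
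\begin{equation*}
\Big(\frac{e^{f}}{f}f_x\Big)_x+\Big(\frac{e^{-f}}{f}f_y\Big)_y=\frac{e^{f}(1-f)}{f^{2}}.
\end{equation*}
\end{abstract}

\maketitle

\section{Introduction}

In 1986, U. Abresch and J. Langer \cite{AL} classified the closed plane curves which shrink homothetically under the curve shortening flow. In 1990, G. Huisken \cite{Hu} showed that type I singularities of the mean curvature flow are modelled on self-shrinkers, that is, on immersions $F$ satisfying
\begin{equation}\label{shr}
\overrightarrow{H}=-F^{\perp}.
\end{equation}
In $\R^4$ there are closed solutions of every genus, because the minimal surfaces of H.B. Lawson \cite{La} in the $3$-sphere solve (\ref{shr}) after a dilation. The Lagrangian case is more rigid. I. Castro and A.M. Lerma \cite{CL2} proved that the Clifford torus is the only closed Lagrangian self-shrinker in $\C^2$ which lies in a sphere.

If $F$ is Lagrangian with Lagrangian angle $\theta$, then $\overrightarrow{H}=i\nabla\theta$, and (\ref{shr}) is equivalent to
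\begin{equation}\label{ang}
d\theta=\langle iF,dF\rangle .
\end{equation}
For a gradient graph $X+iDu(X)$ this reads, after a constant is added to $u$,
\begin{equation}\label{graph}
\sum_{j}\arctan\lambda_j=X\cdot Du-2u,
\end{equation}
where the $\lambda_j$ are the eigenvalues of $D^2u$. R.L. Huang and Z.Z. Wang \cite{HW} proved that convex or concave entire solutions of (\ref{graph}) are quadratic. A. Chau, J.Y. Chen and Y. Yuan \cite{CCY} proved this for all entire solutions, and Q. Ding and Y.L. Xin \cite{DX} settled the pseudo-Euclidean counterpart. So an entire Lagrangian graph is never a non-trivial singularity model, and one is led to ask which topological types can occur.

For closed surfaces in $\C^2$ the following is known. K. Smoczyk showed that the sphere does not occur (cf. Section 2 of \cite{CL2}). J.Y. Chen and J.M.S. Ma \cite{CM} extended this to branched spheres, and proved a compactness theorem in every genus. The known examples are products of Abresch--Langer curves, the surfaces of H. Anciaux \cite{An}, of Y.I. Lee and M.T. Wang \cite{LW} (cf. \cite{CL1}), of D. Joyce, Y.I. Lee and M.P. Tsui \cite{JLT}, and the recent tori of J.Y. Chen \cite{Ch}. All of them have Euler characteristic zero. For the related equation of special Legendrian surfaces in $S^5$, examples of higher genus were found by M. Haskins and N. Kapouleas \cite{HK} (see also \cite{HPO}). These give Lagrangian self-shrinkers in $\C^3$, but not in $\C^2$. In this paper we construct closed Lagrangian self-shrinkers in $\C^2$ of negative Euler characteristic, and we realize all but finitely many of the possible topological types.

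Consider the equation
\begin{equation}\label{E}
\Big(\frac{e^{f}}{f}f_x\Big)_x+\Big(\frac{e^{-f}}{f}f_y\Big)_y=\frac{e^{f}(1-f)}{f^{2}},\qquad f>0 .
\end{equation}
We shall see that each solution generates a Lagrangian self-shrinker on which $f=|F|^2/2$ and $x$ is the Lagrangian angle. Our first result provides solutions which vanish at isolated points and satisfy two period conditions.

\begin{theorem}\label{tA}
There is $\mu_0\in(0,\frac13)$ with the following property. Let $T\in\{\frac{\pi}{2},\pi\}$ and $\mu_*\in(0,\mu_0)$. For every sufficiently large integer $k$ there are numbers $0<y_0<c$ and a smooth solution $f$ of (\ref{E}) on
$$(\R/2T\Z\times\R/2c\Z)\setminus\{(0,\pm y_0)\},$$
even in $x$ and in $y$, such that the following hold.

(i) If $\rho$ is the distance to $P=(0,y_0)$, then for some $\nu\in(0,\frac2k]$,
$$d\log f=\frac2k\,d\log\rho+O(\rho^{\nu-1})\quad\text{near }P .$$

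(ii) The numbers
\begin{equation}\label{per}
\begin{gathered}
l_1=\int_0^{y_0}\frac{e^f}{f}(0,y)\,dy,\qquad l_2=\int_{y_0}^{c}\frac{e^f}{f}(0,y)\,dy,\\
b=\int_0^T\Big(\frac1f-1\Big)(x,0)\,dx
\end{gathered}
\end{equation}
satisfy $l_1=\frac{\pi}{2}$ and $b+T\in\frac{2\pi}{k}\Z$.

(iii) As $k\to\infty$, we have $l_2\to\frac{3\pi}{2}$, $b\to T\mu_*$ and
$$\sup f\to\frac1{1-\mu_*},\qquad \int_0^T\!\!\int_0^c e^f\,dy\,dx\to\frac{2\pi T}{\sqrt{1-\mu_*^2}} .$$
\end{theorem}

\begin{deff}
An immersion of a closed connected surface is called primitive if it is not the composition of a covering map of degree greater than one with another immersion.
\end{deff}

From Theorem \ref{tA} we derive our main result.

\begin{theorem}\label{tB}
There is an integer $k_0$ such that, for every $k\geq k_0$, both the orientable and the non-orientable closed surface of Euler characteristic $2-2k$ admit smooth primitive Lagrangian immersions into $\C^2$ satisfying (\ref{shr}). In particular, there are closed Lagrangian self-shrinkers in $\C^2$ of every genus $k\ge k_0$.
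\end{theorem}

\begin{corollary}\label{cC}
With finitely many exceptions, a closed connected surface admits a Lagrangian self-shrinking immersion into $\C^2$ if and only if its Euler characteristic is even.
\end{corollary}

\begin{rem}
The immersions have no branch points. They are not embeddings, since two sheets cross at the origin. In the orientable case self-intersections are unavoidable, because a closed orientable embedded Lagrangian surface in $\C^2$ is a torus.
\end{rem}

We do not compute $k_0$, and the finitely many surfaces with negative even Euler characteristic greater than $2-2k_0$ remain undecided. In particular, is there an example of genus two? In large genus, on the other hand, there are many examples.

\begin{theorem}\label{tD}
Fix $\mu_*\in(0,\mu_0)$, and put $T=\pi$ in the orientable case and $T=\frac\pi2$ in the non-orientable case. For large $k$, the immersions $F_k$ of Theorem \ref{tB} can be chosen so that
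$$\max|F_k|^2\to\frac{2}{1-\mu_*},\qquad \frac{\mathrm{Area}(F_k)}{k}\to\frac{4\pi T}{\sqrt{1-\mu_*^2}}\qquad(k\to\infty).$$
In both cases, the number of pairwise non-congruent primitive examples of Euler characteristic $2-2k$ tends to infinity with $k$.
\end{theorem}

We start from the solutions of (\ref{E}) which depend only on $y$. They correspond to the surfaces of \cite{LW}, \cite{CL1}. We add a point source of strength $4\pi/k$, which pulls a thin sector of the surface to the origin. Then we close the surface by reflections, as in Lawson's construction \cite{La}. The use of unitary frames is in the spirit of F. H\'elein and P. Romon \cite{HR}.

In section 2 we show how a solution of (\ref{E}) generates a self-shrinker, and we study the linearization of (\ref{E}). Section 3 contains the proof of Theorem \ref{tA}, by a fixed point argument. In section 4 we assemble the closed surfaces and prove Theorems \ref{tB} and \ref{tD}.

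\section{a scalar equation for lagrangian self-shrinkers}

For $f>0$ put
$$v=V(f)=\int_1^f\frac{e^{-t}}{t}\,dt,\qquad g(v)=\frac{e^f(1-f)}{f^2}.$$
The function $V$ is increasing, and $V(f)-\log f$ is smooth up to $f=0$. In terms of $v$, equation (\ref{E}) becomes
\begin{equation}\label{Ev}
(e^{2f}v_x)_x+v_{yy}=g(v).
\end{equation}
Denote
$$Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad S=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},$$
$$R_\varphi=e^{\varphi J},\qquad E_t=e^{itS/2},\qquad K=-iJ,$$
and let $A$ be the antilinear involution $z\mapsto Z\bar z$ of $\C^2$. Then $K$ is a unitary involution commuting with $A$ and $R_\varphi$, and
\begin{equation}\label{alg}
\begin{gathered}
AR_\varphi=R_{-\varphi}A,\qquad ZR_\varphi=R_{-\varphi}Z,\qquad AE_t=E_tA,\\
E_tZE_{-t}=\cos t\,Z-\sin t\,K .
\end{gathered}
\end{equation}
To a function $f$ we associate the $1$-forms
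$$\sigma=\Big(\frac1f-1\Big)dx,\qquad \tau=\frac{e^f}{f}\,dy,\qquad \omega=\frac{e^{-f}}{f}f_y\,dx-\frac{e^f}{f}f_x\,dy,$$
and the $\mathfrak u(2)$-valued form
$$\beta=\tfrac12\big(i\,dx\,I+i\sigma Z+i\tau S+\omega J\big).$$

\begin{lemma}\label{rep}
Let $f$ be a smooth solution of (\ref{E}) on a simply connected domain. Then there is a map $\Phi$ into $U(2)$ with $d\Phi=\Phi\beta$, unique up to a constant left factor. The map
$$F=\sqrt{2f}\,\Phi e_1,\qquad e_1=(1,0)^{t},$$
is a Lagrangian immersion satisfying (\ref{shr}), and $|\overrightarrow{H}|^2\,d\mathrm{Area}=e^f\,dx\,dy$.
\end{lemma}

\begin{proof}
The integrability condition $d\beta+\beta\wedge\beta=0$ amounts to
$$d\sigma=\omega\wedge\tau,\qquad d\tau=\sigma\wedge\omega,\qquad d\omega=-\sigma\wedge\tau .$$
In the first equation both sides equal $f^{-2}f_y\,dx\wedge dy$. In the second, both equal $e^f(f-1)f^{-2}f_x\,dx\wedge dy$. The third is (\ref{E}). Hence $\Phi$ exists, and
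\begin{equation}\label{dF}
dF=\frac{\sqrt{2f}}{2}\,\Phi\begin{pmatrix}d\log f+i\,dx/f\\ \omega+i\tau\end{pmatrix}.
\end{equation}
With $p=f_x$ and $q=e^{-f}f_y$ this gives
$$F_x=\frac{1}{\sqrt{2f}}\,\Phi\begin{pmatrix}p+i\\ q\end{pmatrix},\qquad F_y=\frac{e^f}{\sqrt{2f}}\,\Phi\begin{pmatrix}q\\ i-p\end{pmatrix}.$$
The two column vectors are orthogonal for the Hermitian product. Each has squared norm $W=1+p^2+q^2$, and their determinant is $-W$. So $F$ is a Lagrangian immersion with metric
$$\frac{W}{2f}\,(dx^2+e^{2f}dy^2).$$
Since $\mathrm{tr}\,\beta=i\,dx$, the function $\det\Phi$ is a constant multiple of $e^{ix}$. Therefore $d\theta=dx$. By (\ref{dF}) we also have $\langle iF,dF\rangle=dx$, and (\ref{ang}) follows. Finally $|\overrightarrow{H}|^2=|\nabla x|^2=2f/W$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{refl}
Suppose that the domain is a disc centered on a line $x=\mathrm{const}$ or $y=\mathrm{const}$, and that $f$ is invariant under the reflection $\iota$ in this line. Put $B=A$ in the first case and $B=Z$ in the second. Then $\gamma=\Phi B\Phi^{-1}$ is constant along the line, and $F\circ\iota=\gamma F$. Along the line,
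$$\beta=\tfrac i2\tau S\quad\text{in the first case},\qquad \beta=\tfrac i2(dx\,I+\sigma Z)\quad\text{in the second}.$$
\end{lemma}

\begin{proof}
In the first case $\iota^*$ changes the signs of $dx,\sigma,\omega$ and preserves $\tau$. In the second it changes the signs of $\tau,\omega$ and preserves $dx,\sigma$. In both cases $\iota^*\beta=B\beta B$. Thus $\Phi\circ\iota$ and $B\Phi B$ solve the same linear system, and $\Phi\circ\iota=\gamma\Phi B$ for a constant $\gamma$. Restricting to the line identifies $\gamma$. As $Be_1=e_1$, we get $F\circ\iota=\gamma F$. The formulas for $\beta$ hold because the normal derivative of $f$ vanishes on the line.
\end{proof}

Next we describe the solutions to be perturbed. For $0\le\mu<1$ let
$$w=1+\mu\cos t,\qquad f_\mu=\frac1w,\qquad y=y_\mu(t)=\int_0^t f_\mu e^{-f_\mu}\,dt,$$
and set $c(\mu)=y_\mu(2\pi)$. Regard $f_\mu$ and $v_\mu=V(f_\mu)$ as functions of $y$. They are even, with period $c(\mu)$. Since $\partial_y=we^{f_\mu}\partial_t$,
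$$(v_\mu)_y=\mu\sin t,\qquad (v_\mu)_{yy}=e^{f_\mu}w(w-1)=g(v_\mu).$$
So $f_\mu$ solves (\ref{E}), with $\sigma=\mu\cos t\,dx$ and $\tau=dt$. The corresponding immersion is the surface of Lee and Wang,
$$F=\sqrt{2/w}\,\Big(e^{i(1+\mu)x/2}\cos\tfrac t2,\ ie^{i(1-\mu)x/2}\sin\tfrac t2\Big).$$

Let $\T_\mu=\R/2T\Z\times\R/2c(\mu)\Z$. A function on $\T_\mu$ will be called even if it is even both in $x$ and in $y$. The linearization of (\ref{Ev}) at $v_\mu$ is
$$L_\mu\xi=e^{2f_\mu}\xi_{xx}+\xi_{yy}-q_\mu\xi,\qquad q_\mu=g'(v_\mu)=-e^{2f_\mu}(2w^2-2w+1).$$

\begin{lemma}\label{nondeg}
There is $\mu_0\in(0,\frac13)$ such that, for $0<\mu<\mu_0$ and $T\in\{\frac\pi2,\pi\}$, the operator $L_\mu$ has no non-zero even element in its kernel.
\end{lemma}

\begin{proof}
Expand in the functions $\cos(j\pi x/T)$. It suffices to show that no square of an integer is an eigenvalue $\lambda$ of
$$\zeta_{yy}-q_\mu\zeta=\lambda e^{2f_\mu}\zeta,\qquad \zeta_y(0)=\zeta_y(c(\mu))=0 .$$
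The eigenvalues $\lambda_0>\lambda_1>\cdots$ depend continuously on $\mu$. For $\mu=0$ we have $f_\mu=1$ and $c=2\pi/e$, so $\lambda_m=1-m^2/4$. Hence $\lambda_1<1$ for small $\mu$.

The positive function $\zeta=we^{-f_\mu}$ has $\zeta_y=(w+1)w_t$, which vanishes at both ends. Using $w_{tt}=1-w$ and $w_t^2=\mu^2-(w-1)^2$, we find
$$\zeta_{yy}=e^{2f_\mu}\zeta\,(\mu^2+2w-2w^2).$$
So $\zeta$ is the principal eigenfunction, and $\lambda_0=1+\mu^2\in(1,2)$.

It remains to exclude $\lambda=0$. The solutions of $\zeta_{yy}=q_\mu\zeta$ with $\zeta_y(0)=0$ are the multiples of $\zeta=\partial_\mu v_\mu$, the derivative being taken at fixed $y$. Differentiating $(v_\mu)_y(c(\mu))=0$ in $\mu$, we obtain
$$\zeta_y(c(\mu))=-c'(\mu)\,e^{1/(1+\mu)}\mu(1+\mu).$$
This is not zero, because
$$c'(\mu)=\frac{d}{d\mu}\int_0^{2\pi}\frac{e^{-1/w}}{w}\,dt=-\mu\int_0^{2\pi}\frac{e^{-1/w}}{w^3}\cos^2t\,dt<0 .$$
\end{proof}

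\section{singular solutions of the scalar equation}

Fix $T$ and $\mu_*$ as in Theorem \ref{tA}, and a compact interval $\mathcal I\subset(0,\mu_0)$ with $\mu_*$ in its interior. We identify the tori $\T_\mu$, $\mu\in\mathcal I$, with one another by rescaling $y$ linearly. This only introduces constant factors which are continuous in $\mu$. Unless stated otherwise, constants depend only on $T$ and $\mathcal I$.

For a measurable function $a$ on $\T_\mu$ with $1\le a\le e^4$, write
$$D_au=(au_x)_x+u_{yy}.$$
We recall two classical facts. The first is the De Giorgi--Nash estimate (cf. Theorem 8.24 in \cite{GT}). For the Green function in the second, see \cite{LSW}. Its two-sided bound follows by integrating D.G. Aronson's Gaussian bounds \cite{Ar} for the heat kernel of $D_a$ on $\R^2$ against $e^{-t}dt$, and summing over the lattice.

\begin{lemma}\label{lin}
There are $\alpha\in(0,1)$ and $C$, independent of $a$ and of $\mu\in\mathcal I$, such that the following hold.

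(a) If $u\in H^1$ and $D_au\in L^2$, then
$$\|u\|_{C^\alpha}\le C(\|u\|_{L^2}+\|D_au\|_{L^2}).$$
The corresponding interior estimate holds on subdomains.

(b) For each point $P$ there is a unique function $\Gamma_P$ such that
\begin{equation}\label{dual}
\int\Gamma_P\,h=\big((1-D_a)^{-1}h\big)(P)\qquad\text{for all }h\in L^2 .
\end{equation}
It lies in $W^{1,p}$ for $p<2$ and in $H^1_{loc}$ away from $P$, and $(1-D_a)\Gamma_P=\delta_P$ in the sense of distributions. Moreover,
$$C^{-1}\ell_P\le\Gamma_P\le C\ell_P,\qquad \ell_P=1+\log^+\frac{1}{\mathrm{dist}(\cdot,P)} .$$
\end{lemma}

Near the singular point, the coefficient $e^{2f}$ will not be uniformly close to $e^{2f_\mu}$. The next lemma shows that closeness in $L^2$ is enough.

\begin{lemma}\label{inv}
There are $\delta_0>0$ and $C$ with the following property. Let $\mu\in\mathcal I$, and let $a$ be even, with $1\le a\le e^4$ and $\|a-e^{2f_\mu}\|_{L^2}\le\delta_0$. Then for each even $h\in L^2$ the equation $D_au-q_\mu u=h$ has a unique even solution $u\in H^1$, and
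$$\|u\|_{H^1}+\|u\|_{C^\alpha}\le C\|h\|_{L^2}.$$
\end{lemma}

\begin{proof}
By the energy estimate, Lemma \ref{lin}(a) and the Fredholm alternative, it suffices to prove $\|u\|_{L^2}\le C\|h\|_{L^2}$. If this fails for every $\delta_0$ and $C$, there are $\mu_n\to\mu\in\mathcal I$, coefficients $a_n\to e^{2f_\mu}$ in $L^2$, and even functions $u_n$ with
$$\|u_n\|_{L^2}=1,\qquad D_{a_n}u_n-q_{\mu_n}u_n\to0\quad\text{in }L^2 .$$
The $u_n$ are bounded in $H^1$. A subsequence converges, weakly in $H^1$ and strongly in $L^2$, to an even function $u\neq0$. For smooth $\phi$ we have $a_n\phi_x\to e^{2f_\mu}\phi_x$ in $L^2$, so we can pass to the limit in the weak formulation. Thus $L_\mu u=0$, contrary to Lemma \ref{nondeg}.
\end{proof}

{\bf Proof of Theorem \ref{tA}:}

Put $\epsilon=2/k$, and choose $b_k$ with
$$b_k+T\in\tfrac{2\pi}{k}\Z,\qquad |b_k-T\mu_*|\le\tfrac{\pi}{k}.$$
We look for $\mu\in\mathcal I$, $t_0\in[\frac\pi4,\frac{3\pi}4]$ and an even function $v=v_\mu+\xi$ on $\T_\mu$ such that
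\begin{equation}\label{src}
(e^{2f}v_x)_x+v_{yy}=g(v)+2\pi\epsilon(\delta_P+\delta_{P'}),\qquad l_1=\frac\pi2,\qquad b=b_k .
\end{equation}
Here $y_0=y_\mu(t_0)$, $P=(0,y_0)$ and $P'=(0,-y_0)$. Write $\ell=\ell_P+\ell_{P'}$.

\emph{Step 1. Definition of a map.} Let $M\ge1$ be a constant to be fixed below, and let $k$ be large in terms of $M$. Let $\mathcal K$ be the set of even functions $\eta\in L^2$ such that
$$\eta\le M\epsilon,\qquad \frac{1}{|\T_\mu|}\int_{\T_\mu}\exp\Big(\frac{|\eta|}{M\epsilon}\Big)\le2 .$$
This set is convex, closed and bounded in $L^2$, and does not depend on $\mu$.

Take $(\eta,\mu,t_0)\in\mathcal K\times\mathcal I\times[\frac\pi4,\frac{3\pi}4]$. As $f_\mu\le\frac32$, we have $v_\mu+\eta\le V(2)$ for large $k$. So we can define
$$a=\exp\big(2V^{-1}(v_\mu+\eta)\big)\in[1,e^4],\qquad N=g(v_\mu+\eta)-g(v_\mu)-q_\mu\eta .$$
On $(-\infty,V(2)]$ the function $f=V^{-1}(v)$ is comparable to $e^v$, and $\frac{d}{dv}=fe^f\frac{d}{df}$. Hence $e^{2f}$ is Lipschitz in $v$ there, and $|g''(v)|\le Ce^{2|v|}$. If $M\epsilon\le\frac1{16}$, it follows that
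$$|N|\le C\eta^2e^{2|\eta|}\le CM^2\epsilon^2\exp\Big(\frac{|\eta|}{4M\epsilon}\Big).$$
Therefore, with $C$ independent of $M$,
\begin{equation}\label{small}
\|a-e^{2f_\mu}\|_{L^2}\le CM\epsilon,\qquad \|N\|_{L^4}\le CM^2\epsilon^2 .
\end{equation}

Let $\Gamma=\Gamma_P+\Gamma_{P'}$ be given by Lemma \ref{lin} for this $a$. It is even. For large $k$, Lemma \ref{inv} gives an even solution $u$ of
$$D_au-q_\mu u=N+2\pi\epsilon(1-q_\mu)\Gamma .$$
Set $\xi=u-2\pi\epsilon\Gamma$. Then
\begin{equation}\label{xi}
D_a\xi-q_\mu\xi=N+2\pi\epsilon(\delta_P+\delta_{P'}).
\end{equation}
If $M^2\epsilon\le1$, then (\ref{small}) gives $\|u\|_{H^1}+\|u\|_{C^\alpha}\le C\epsilon$. So there is $C_1\geq1$, independent of $M$, such that
\begin{equation}\label{two}
-C_1\epsilon\ell\le\xi\le C_1\epsilon-C_1^{-1}\epsilon\ell .
\end{equation}
Now fix $M\ge C_1$ so large that the average of $\exp(C_1\ell/M)$ is at most $2$, for all $\mu$ and $t_0$. Then $\xi\in\mathcal K$.

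Let $l_1,l_2,b$ be the integrals (\ref{per}) for $\hat f=V^{-1}(v_\mu+\xi)$ and $c=c(\mu)$. For large $k$, (\ref{two}) implies
\begin{equation}\label{dom}
\Big|\frac1{\hat f}-\frac1{f_\mu}\Big|+\Big|\frac{e^{\hat f}}{\hat f}-\frac{e^{f_\mu}}{f_\mu}\Big|\le C|\xi|e^{|\xi|}\le C\epsilon\,\mathrm{dist}(\cdot,\{P,P'\})^{-1/2}.
\end{equation}
The right side is integrable along segments. Since $\tau=dt$ and $\sigma=\mu\cos t\,dx$ for $f_\mu$, we get
\begin{equation}\label{app}
l_1=t_0+O(\epsilon),\qquad l_2=2\pi-t_0+O(\epsilon),\qquad b=T\mu+O(\epsilon).
\end{equation}
Define
$$\mathcal F(\eta,\mu,t_0)=\Big(\xi,\ \mu+\frac{b_k-b}{T},\ t_0+\frac\pi2-l_1\Big).$$
By (\ref{app}), the last two components are $\mu_*+O(\epsilon)$ and $\frac\pi2+O(\epsilon)$. Hence, for large $k$, $\mathcal F$ maps $\mathcal K\times\mathcal I\times[\frac\pi4,\frac{3\pi}4]$ into itself.

\emph{Step 2. The fixed point.} The functions $u$ are bounded in $C^\alpha$. The functions $\Gamma$ are bounded by $C\ell$, and are uniformly H\"older continuous away from their poles by Lemma \ref{lin}(a). So the image of $\mathcal F$ is relatively compact in $L^2\times\R^2$.

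To check continuity, let $(\eta_n,\mu_n,t_n)\to(\eta,\mu,t_0)$. Then $a_n\to a$ in $L^2$. Also $N_n\to N$ in measure, and hence in $L^2$ by (\ref{small}). For $h\in L^2$, the functions $(1-D_{a_n})^{-1}h$ are bounded in $H^1$ and in $C^\alpha$. Passing to the limit as in Lemma \ref{inv}, we see that they converge uniformly to $(1-D_a)^{-1}h$. By (\ref{dual}), the corresponding functions $\Gamma_n$ converge weakly to $\Gamma$. By the bounds above, the convergence holds in $L^2$ and locally uniformly away from $P,P'$. The same limiting argument and the uniqueness in Lemma \ref{inv} now give $u_n\to u$ uniformly. Finally, $l_1$ and $b$ converge, because their integrands are uniformly integrable by (\ref{dom}).

By Schauder's theorem, $\mathcal F$ has a fixed point. At this point $\eta=\xi$, $l_1=\frac\pi2$ and $b=b_k$. Put $v=v_\mu+\xi$ and $f=V^{-1}(v)$, so that $a=e^{2f}$. Adding $(v_\mu)_{yy}=g(v_\mu)$ to (\ref{xi}), we obtain (\ref{src}). Away from $P,P'$ the function $v$ is H\"older continuous, hence so is $a$, and $v$ is smooth by Schauder theory. This proves (ii). By (\ref{app}) we have $\mu=\mu_*+O(\epsilon)$ and $t_0=\frac\pi2+O(\epsilon)$. Then (iii) follows from (\ref{two}), (\ref{app}) and
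$$\max f_\mu=\frac1{1-\mu},\qquad \int_0^{c(\mu)}e^{f_\mu}dy=\int_0^{2\pi}\frac{dt}{w}=\frac{2\pi}{\sqrt{1-\mu^2}} .$$

\emph{Step 3. The singularity.} In this step constants may depend on $k$. Put $\nu=\epsilon/(2C_1)$. For large $k$, (\ref{two}) gives, near $P$,
$$C^{-1}\rho^{1/4}\le f\le C\rho^{2\nu},\qquad |v|\le C|\log\rho|,\qquad |g(v)|+|g'(v)|\le C\rho^{-1/2}.$$
The derivatives of $a=e^{2f}$ with respect to $v$ are $O(f)$. Rescale the annulus $\{\delta/4<\rho<4\delta\}$ to unit size, and apply the interior De Giorgi--Nash and Schauder estimates to (\ref{Ev}). On successively smaller annuli we obtain, in the rescaled norms,
$$\|v\|_{C^\alpha}\le C|\log\delta|,\qquad \|a-1\|_{C^\alpha}\le C\delta^{2\nu}|\log\delta|,\qquad \|v\|_{C^{1,\alpha}}\le C|\log\delta|,$$
$$\|a-1\|_{C^{1,\alpha}}\le C\delta^{2\nu}|\log\delta|^2,\qquad \|v\|_{C^2}\le C|\log\delta| .$$
Consequently, on a punctured disc around $P$,
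$$\Delta v=g(v)-\big((a-1)v_x\big)_x=O(\rho^{\nu-2}).$$
Since $0<\nu<1$, the Newtonian potential of the right side is bounded, with gradient $O(\rho^{\nu-1})$. The difference between $v$ and this potential is harmonic in the punctured disc and is $O(|\log\rho|)$. So it is the sum of a smooth function and a multiple $m\log\rho$. Thus
$$dv=m\,d\log\rho+O(\rho^{\nu-1}).$$
The flux of $(av_x,v_y)$ through the circle of radius $\delta$ about $P$ therefore tends to $2\pi m$ as $\delta\to0$. By (\ref{src}) it tends to $2\pi\epsilon$. Hence $m=\epsilon$. As $d\log f=e^fdv$ and $f=O(\rho^{\nu})$, assertion (i) follows. \qed

\section{closed self-shrinking solutions to lagrangian mean curvature flow}

Let $f$ be given by Theorem \ref{tA}, with $k$ large, and put $s=\pi/k$. We regard
$$Q=[0,T]\times[0,c]$$
as a pentagon, whose fifth vertex is $P$. Its sides are
$$I_-=\{0\}\times[0,y_0],\qquad I_+=\{0\}\times[y_0,c],\qquad I_T=\{T\}\times[0,c],$$
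$$I_0=[0,T]\times\{0\},\qquad I_c=[0,T]\times\{c\}.$$
The set $Q\setminus\{P\}$ is simply connected, so Lemma \ref{rep} gives $\Phi$ and $F$ on it. The function $f$ is even across each side. Lemma \ref{refl} therefore gives five involutions $\gamma_-,\gamma_+,\gamma_T,\gamma_0,\gamma_c$ of $\C^2$, and $F$ continues smoothly across each side by the corresponding involution. We shall show that these five maps generate a finite group.

Near $P$ write $(x,y-y_0)=\rho(\cos\vartheta,\sin\vartheta)$ with $|\vartheta|\le\frac\pi2$, and put
$$z=\rho^{1/k}R_{-\vartheta/k}e_1\in\R^2 .$$
This maps a half disc around $P$ conformally onto a sector of angle $s$.

\begin{lemma}\label{vertex}
The constant factor in $\Phi$ can be chosen so that, for some $\kappa>0$,
$$\Phi=R_{-\vartheta/k}+O(\rho^\nu),\qquad F=\kappa z+O(\rho^\nu)|z|,\qquad dF=\kappa\,dz+O(\rho^\nu)|dz| .$$
\end{lemma}

\begin{proof}
Integrating (i) of Theorem \ref{tA}, we get $\sqrt{2f}=\kappa\rho^{1/k}(1+O(\rho^\nu))$. Since $\nu\le2/k$ and $k\geq4$, we have $e^{\pm f}=1+O(\rho^\nu)$ and $1/f=O(\rho^{\nu-1})$. Hence
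$$\omega=-\frac2k\,d\vartheta+O(\rho^{\nu-1}),\qquad \beta=-\frac1kJ\,d\vartheta+O(\rho^{\nu-1}).$$
It follows that $\Psi=\Phi R_{\vartheta/k}$ satisfies $d\Psi=O(\rho^{\nu-1})$. Integrating along rays and circular arcs, we see that $\Psi$ has a limit at $P$, attained with error $O(\rho^\nu)$. We normalize this limit to be $I$. The first two formulas follow. For the third, compare (\ref{dF}) with
$$dz=\frac{\rho^{1/k}}{k}\,R_{-\vartheta/k}\begin{pmatrix}d\log\rho\\-d\vartheta\end{pmatrix}.$$
\end{proof}

\begin{lemma}\label{five}
With this normalization,
$$\gamma_\pm=R_{\mp s}A,\qquad \gamma_0=\gamma_c=K,\qquad \gamma_T=e^{iT}R_{s+b}A .$$
\end{lemma}

\begin{proof}
By Lemmas \ref{refl} and \ref{vertex}, on $I_\pm$ we have
$$\Phi(0,y)=R_{\mp s/2}E_t,\qquad t=\int_{y_0}^y\tau .$$
Then (\ref{alg}) gives $\gamma_\pm=\Phi A\Phi^{-1}=R_{\mp s}A$.

At the corner $(0,0)$ we have $t=-l_1=-\frac\pi2$. As $E_{-\pi/2}ZE_{\pi/2}=K$ and $K$ commutes with $R_{s/2}$, we get $\gamma_0=K$. Integrating along $I_0$ and using $iK=J$, we obtain
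$$\Phi(T,0)=R_{s/2}E_{-\pi/2}\,e^{iT/2}e^{ibZ/2}=e^{iT/2}R_{(s+b)/2}E_{-\pi/2}.$$
So on $I_T$ we have $\Phi=e^{iT/2}R_{(s+b)/2}E_{t'}$ for a real function $t'$. This gives $\gamma_T=e^{iT}R_{s+b}A$.

Finally, evaluate $\gamma_c=\Phi Z\Phi^{-1}$ at the two ends of $I_c$. By (\ref{alg}),
$$\gamma_c=\cos l_2\,R_{-s}Z-\sin l_2\,K=\cos t'\,R_{s+b}Z-\sin t'\,K ,$$
where $t'$ is taken at $(T,c)$. The entries of $K$ are imaginary, so the real parts give
$$\cos l_2\,R_{-s}=\cos t'\,R_{s+b}.$$
For large $k$ we have $0<b+2s<\pi$ by Theorem \ref{tA}(iii). Hence $R_{-s}$ and $R_{s+b}$ are linearly independent, and $\cos l_2=0$. Since $l_2$ is close to $\frac{3\pi}2$, it equals $\frac{3\pi}2$. Therefore $\gamma_c=K$.
\end{proof}

{\bf Proof of Theorem \ref{tB}:}

\emph{Step 1. The group.} The involutions $\gamma_\pm$ generate the dihedral group
$$\mathcal D=\{R_{js}A^j:\ j\in\Z/2k\Z\}$$
of order $2k$. The involution $K$ commutes with $\mathcal D$. It does not belong to $\mathcal D$, since it is complex linear with determinant $-1$. So $\mathcal G=\mathcal D\times\{I,K\}$ has order $4k$.

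We have $-I=R_\pi$ and $iI=KR_{\pi/2}$. By Lemma \ref{five},
\begin{equation}\label{top}
\gamma_T=R_{s+b+T}A\quad\text{if }T=\pi,\qquad \gamma_T=KR_{s+b+T}A\quad\text{if }T=\frac\pi2 .
\end{equation}
By Theorem \ref{tA}(ii), $s+b+T$ is an odd multiple of $s$. Hence $\gamma_T\in\mathcal D$ in the first case and $\gamma_T\in K\mathcal D$ in the second. Thus the five involutions generate $\mathcal G$.

\emph{Step 2. The surface.} Let $\Sigma$ be the quotient of $\mathcal G\times Q$ in which $(\gamma,p)$ is identified with $(\gamma\gamma',p)$ whenever $p$ lies on the side with involution $\gamma'$. At each of the four right-angled corners of $Q$, the two adjacent involutions are distinct and commute. So four copies of $Q$ meet cyclically there. At $P$ the adjacent involutions generate $\mathcal D$, and $2k$ copies meet cyclically. Thus $\Sigma$ is a closed connected surface. It has $4k$ faces, $10k$ edges and $4k+2$ vertices, so
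$$\chi(\Sigma)=2-2k .$$

An orientation of $\Sigma$ is the same as a function $o:\mathcal G\to\{\pm1\}$ with $o(\gamma\gamma')=-o(\gamma)$ for each of the five involutions $\gamma'$. The conditions for $\gamma_\pm$ and $K$ hold exactly when
$$o(K^mR_{js}A^j)=\pm(-1)^{m+j}.$$
By (\ref{top}), the remaining condition holds for $T=\pi$ and fails for $T=\frac\pi2$. So $\Sigma$ is orientable of genus $k$ if $T=\pi$, and non-orientable if $T=\frac\pi2$.

\emph{Step 3. The immersion.} Put $F(P)=0$ and define $F(\gamma,p)=\gamma F(p)$. This is well defined on $\Sigma$, because each involution fixes the image of its side. Let $P_1,P_2\in\Sigma$ be the classes of $(I,P)$ and $(K,P)$, which are the two points lying over $P$. Near any other point of $\Sigma$, unfolding the adjacent copies of $Q$ gives a chart in which, by Lemma \ref{refl}, $F$ is the map of Lemma \ref{rep} composed with an element of $\mathcal G$. Unitary and antiunitary maps preserve both the Lagrangian condition and (\ref{shr}). So $F$ is a smooth Lagrangian self-shrinking immersion on $\Sigma\setminus\{P_1,P_2\}$.

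The group $\mathcal D$ preserves $\R^2$. On this plane, $\gamma_\pm$ are the reflections in the lines at angles $\mp s/2$, which bound the sector covered by $z$. Hence $z$ extends equivariantly to a chart around $P_1$. By Lemma \ref{vertex}, $F$ is of class $C^1$ in this chart, and its differential at $P_1$ is $\kappa$ times the inclusion $\R^2\to\C^2$. So $F$ maps a neighborhood of $P_1$ onto a $C^1$ Lagrangian graph over a disc in $\R^2$. This graph has the form $X+iDu(X)$, where $u\in C^2$ is smooth for $X\ne0$.

By (\ref{ang}), after adding a constant to $u$, equation (\ref{graph}) holds on the punctured disc. By continuity it holds on the whole disc. A $C^2$ solution of this elliptic equation is smooth (cf. Lemma 17.16 in \cite{GT}). Using $X$ as a chart at $P_1$, we conclude that $F$ is a smooth Lagrangian immersion satisfying (\ref{shr}) near $P_1$. Applying $K$ gives the same conclusion near $P_2$.

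Finally, $|F|^2=2f>0$ away from $P_1,P_2$, so $F^{-1}(0)=\{P_1,P_2\}$. The tangent planes at these points are $\R^2$ and $K\R^2=i\R^2$. If $F$ factored through a covering of degree greater than one, there would be a second point of $F^{-1}(0)$ with tangent plane $\R^2$. Hence $F$ is primitive. \qed

\medskip
{\bf Proof of Corollary \ref{cC}:}

If $\Sigma$ has a Lagrangian immersion into $\C^2$, then $T\Sigma\oplus T\Sigma$ is trivial. Therefore $w_1(\Sigma)^2=0$, which for a closed surface means that $\chi(\Sigma)$ is even. Conversely, Theorem \ref{tB} covers all but finitely many closed surfaces of even Euler characteristic. \qed

\medskip
{\bf Proof of Theorem \ref{tD}:}

Let $F_k$ be the immersion constructed above for the given $\mu_*$ and $T$. Then $\max|F_k|^2=2\sup f$. By (\ref{shr}) we have $\Delta|F_k|^2=4-2|\overrightarrow{H}|^2$. Integrating and using Lemma \ref{rep}, we get
$$\mathrm{Area}(F_k)=\frac12\int_\Sigma|\overrightarrow{H}|^2=2k\int_Qe^f\,dx\,dy .$$
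Both limits now follow from Theorem \ref{tA}(iii).

If a closed self-shrinker and its translate by a vector $p$ both satisfy (\ref{shr}), then $p$ is everywhere tangent. At a maximum of $\langle F,p\rangle$ it is also normal, so $p=0$. Hence a congruence between closed self-shrinkers fixes the origin and preserves $\max|F|$. Given $n$, choose $n$ distinct values of $\mu_*$. For all large $k$, the $n$ resulting immersions have distinct values of $\max|F|$, and so they are pairwise non-congruent. \qed

\end{document}
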